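# Rates of multiple mixing for Kochergin, Arnol'd and unipotent flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the individual $k$-fold correlations of a shearing flow by a Gowers–Host–Kra seminorm. We deduce that a Kochergin flow of any genus is polynomially mixing of all orders exactly when its base has a polynomial rate in the mean ergodic theorem. On the torus this means exactly that the rotation number is Diophantine. We also show that time-changes of unipotent flows are $k$-fold mixing with exponent $c^k$. Finally, for almost every Arnol'd flow on the torus, correlations of every order $k\ge3$ decay like a power of $\log\log t$ and no faster, although those of order two decay like a power of $\log t$.

## 1. Introduction

Let $(f_t)$ be a measurable flow preserving a Borel probability measure $\mu$ on a separable metric space $(X,d)$, with $d\le1$. Let $\|\phi\|$ be the larger of $\sup|\phi|$ and the Lipschitz constant of $\phi$. The rate of $k$-fold mixing is
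$$\mathcal E_k(\Delta)=\sup\Big|\int\prod_{i=1}^k\phi_i\circ f_{t_i}\,d\mu-\prod_{i=1}^k\int\phi_i\,d\mu\Big|,$$
where $\|\phi_i\|\le1$ and $|t_i-t_j|\ge\Delta$ for $i\ne j$. Positive constants $C,c$ depend only on the flow and may change from line to line.

### Special flows

As usual, we study area-preserving surface flows through their special representations. Let $\lambda$ be Lebesgue measure on $\mathbb T=\mathbb R/\mathbb Z$, and let $Z\ni0$ be a finite set. Let $T$ be a bijection of $\mathbb T$ that is a translation on each component of $\mathbb T\setminus Z$, that is, an interval exchange (IET). Put $\rho(x)=\operatorname{dist}(x,Z)$.

The roof $\Phi$ is $C^2$ off $Z$ and always satisfies
$$\inf\Phi>0,\qquad \int\Phi=1,\qquad \Phi\in L^p\text{ for some }p>1,\qquad|\Phi''|\le C\rho^{-C}.$$
The special flow moves the points of $X=\{(x,r):0\le r<\Phi(x)\}$ up at unit speed, jumping from $(x,\Phi(x))$ to $(Tx,0)$. We take $d\mu=dx\,dr$ and $d=\min(1,|x-x'|+|r-r'|)$.

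The roof has *finite type* if, on each side of each point of $Z$, either $\Phi''$ is bounded or $\Phi''\asymp\rho^{-2-\gamma}$ for some $\gamma\in[0,1)$ depending on the side. The case $\gamma>0$ is a *power singularity* and comes from a degenerate saddle. A *Kochergin flow* has power singularities on both sides of every point of $Z$.

An *Arnol'd flow on the torus* has $Tx=x+\alpha$, $Z=\{0\}$ and
$$\Phi(x)=-a\log x-b\log(1-x)+g(x),$$
where $a,b>0$, $a\ne b$, $|g'|\le C\rho^{-1/2}$ and $|g''|\le C\rho^{-2}$.

### Previous results

The best results on multiple mixing of these flows that I know are those of Kanigowski and Ravotti [KR].

* **Kochergin flows.** Kochergin [Ko] proved mixing. Polynomial two-fold rates are known on the torus, under arithmetic conditions, for $\gamma\le2/5$ [F] and for $\gamma$ near $1$ [FFK]. For a rotation with one singularity, [KR, Theorems 1 and 2] give mixing of all orders, with polynomial rates when $q_{n+1}\le Cq_n\log^2q_n$. The latter proof takes its two-fold rate from [FFK]. Higher genus is left to future work in [KR].
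* **Unipotent flows.** Polynomial mixing of all orders is due to [BEG]. For smooth time-changes that are constant outside a compact set, it is due to [FU, R2] for $k=2$ and to [KR, Theorem 5] for all $k$. The exponent in [KR] loses a factor of at least $k^2$ between orders $k$ and $k+1$.
* **Arnol'd flows.** Typically, two-fold correlations decay like a power of $\log t$ [SK, R1], and this is sharp [L]. Mixing of all orders is known without a rate [FK, KKU, KR]. The higher-order rate is the subject of [KL, Question 7].

### New results

Write $S_n$ for Birkhoff sums over $T$, and put
$$e(n)=\sup_{\|\psi\|\le1}\Big\|\tfrac1nS_n\psi-\int\psi\Big\|_{L^1(\lambda)}.$$
If $T$ is ergodic, then $e(n)\to0$ by the Arzelà–Ascoli theorem.

**Theorem A.** Every Kochergin flow over an ergodic IET is mixing of all orders. For such a flow the following are equivalent:

1. $e(n)\le Cn^{-c}$ for some $C,c>0$;
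2. $\mathcal E_2(\Delta)\le C\Delta^{-c}$ for some $C,c>0$;
3. there is $c>0$ with $\mathcal E_k(\Delta)\le C_k\Delta^{-c^k}$ for all $k\ge2$.

For the rotation by $\alpha$, these hold if and only if $\alpha$ is not a Liouville number.

Moreover, for almost every irreducible IET, (3) holds for every roof of finite type with at least one power singularity.

**Theorem B.** For almost every $\alpha$, every Arnol'd flow on the torus has $\mathcal E_2(\Delta)\le C(\log\Delta)^{-c}$, whereas for every $k\ge3$ and all large $\Delta$,
$$c\,(\log\log\Delta)^{-15}\le\mathcal E_k(\Delta)\le C_k(\log\log\Delta)^{-c/2^k}.$$

Thus the quantitative form of Rokhlin's question has a negative answer among surface flows: $\mathcal E_3$ is not bounded by any power of $\mathcal E_2$.

Next let $G$ be a connected semisimple Lie group with finite centre and no compact factors. Let $\Gamma$ be an irreducible lattice and $X=\Gamma\backslash G$. Use the distance induced by a left-invariant Riemannian metric, truncated at $1$. Let $u_w=\exp(wU)$ be a nontrivial unipotent subgroup, and choose $Y$ with $[Y,U]=U$ by the Jacobson–Morozov theorem.

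**Theorem C.** Suppose that $\beta$ and $Y\beta$ are bounded and Lipschitz, $\inf\beta>0$ and $\int\beta\,d\mathrm{vol}=1$. Then the flow of $U/\beta$, with $d\mu=\beta\,d\mathrm{vol}$, satisfies $\mathcal E_k(\Delta)\le C_k\Delta^{-c^k}$ for all $k$.

Theorem A extends Theorems 1 and 2 of [KR] to all genera and all exponents, with the optimal arithmetic condition. In higher genus even its two-fold rate appears to be new. Both bounds for $k\ge3$ in Theorem B are new. Theorem C replaces factorially small exponents by geometric ones and removes the compact support assumption. The numerical exponents are not claimed to be optimal.

Combining shearing with the Cauchy–Schwarz inequality goes back to Marcus [M] and is the basis of [KR]. Here many Cauchy–Schwarz steps are made on a single transversal arc, as in Gowers's generalized von Neumann inequality [G]. No towers are needed, and mixing is not assumed.

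## 2. Shearing and seminorms

Let $\mathcal L(R)$ be the set of $R$-Lipschitz functions $X\to[-1,1]$. Throughout this section we assume:

**(T)** There is $A\ge1$ such that, for all $R\ge2$ and $|u|\le R$, every $x$ outside a set of measure at most $1/R$ satisfies
$$d(f_ux,f_{u+r}y)\le R^A\big(d(x,y)+|r|\big)\qquad\text{for all }y\in X,\ r\in\mathbb R.$$

**Definition.** Times $t_1<\dots<t_k$, $k\ge2$, are *$K$-sheared* if there are random variables $x\in X$, $(z,v)\in X^k\times\mathbb R^k$ and $\sigma\in[0,1]$ such that:

* $x$ has law $\mu$, and $\sigma$ is uniform and independent of $(z,v)$;
* $v_1=0$ and $\max_i|v_i|\ge K$;
* with probability at least $1-1/K$, we have $d(f_{t_i}x,f_{v_i\sigma}z_i)\le1/K$ for all $i$.

This property is unchanged by translating all the times.

For $h=(h_l^0,h_l^1)_{l\le m}$ and $\omega\in\{0,1\}^m$, put $h^\omega=\sum_lh_l^{\omega_l}$. Following [G, HK], define
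$$\partial_h\phi=\prod_\omega\phi\circ f_{h^\omega},\qquad[\phi]_{H_1,\dots,H_m}=\mathbb E_h\int\partial_h\phi\,d\mu ,$$
where $h_l^0,h_l^1$ are uniform in $[0,H_l]$ and all are independent.

For a bounded real function $F$ of $m$ independent variables, the box norm is defined by $\|F\|_\square^{2^m}=\mathbb E\prod_\omega F(h_1^{\omega_1},\dots,h_m^{\omega_m})\ge0$. We use two standard consequences of the Cauchy–Schwarz inequality:
$$\Big|\mathbb E\prod_\omega F_\omega(h_1^{\omega_1},\dots,h_m^{\omega_m})\Big|\le\prod_\omega\|F_\omega\|_\square,\qquad\Big|\mathbb E\,F\prod_{l=1}^mb_l\Big|\le\|F\|_\square. \tag{2.1}$$
In the second, $|b_l|\le1$ and $b_l$ does not depend on the $l$-th variable.

**Lemma 2.1.** Let $Q\ge2^m$, $\phi\in\mathcal L(Q)$ and $h_l^0,h_l^1\in[0,Q]$. Outside a set of measure $1/Q$, the function $\partial_h\phi$ agrees with a member of $\mathcal L(Q^{2A+2})$.

*Proof.* Apply (T) with $R=Q^2$ to each of the $2^m$ factors. Extend the product from the resulting set by McShane's theorem, and truncate it to $[-1,1]$. ∎

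**Theorem 2.2.** Put $B=11A^2$. Let $k\ge2$, $Q\ge2^k$, $1\le H_l\le Q$ and $\phi_i\in\mathcal L(Q)$. Suppose that every subfamily of at least two of the times $t_1<\dots<t_k$ is $Q^{B^k}$-sheared. Then for each $j$,
$$\Big|\int\prod_{i=1}^k\phi_i\circ f_{t_i}\,d\mu\Big|^{2^{k-1}}\le C_k\big([\phi_j]_{H_1,\dots,H_{k-1}}+Q^{-1}\big).$$

*Proof.* Write $\Psi_I=\prod_{i\in I}\phi_i\circ f_{t_i}$ and $[k]=\{1,\dots,k\}$. We first show, with $m=k-|I|$, that
$$\Big|\int\Psi_{[k]}\,d\mu\Big|\le\sum_{j\in I\subsetneq[k]}[\Psi_I]_{H_1,\dots,H_m}^{1/2^m}+O_k(1/Q). \tag{2.2}$$

Set $D=Q^{2A+4}$, $L=D^kQ^3$ and $K=Q^{B^k}$, so that $K\ge DL^A$. Take $x,z,v,\sigma$ from the definition. Independently of these, take independent uniform variables $u\in[0,L]$ and $h_l\in[0,H_l]$. Put
$$x_i=f_{t_i+u}x,\qquad y_i=f_{u+v_i\sigma}z_i .$$
By (T) with $R=L$, we have $d(x_i,y_i)\le1/D$ for all $i$, outside an event of probability $O_k(1/Q)$. Hence
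$$\int\Psi_{[k]}\,d\mu=\mathbb E\prod_i\phi_i(y_i)+O_k(1/Q).$$

Let $V=\max_i|v_i-v_j|$. Since $v_1=0$, we have $|v_i|\le2V$ and $V\ge K/2$. One of the $k$ intervals $(VD^{-p-1},VD^{-p}]$, $0\le p<k$, contains none of the numbers $|v_i-v_j|$. For the first such $p$, let
$$I=\{i:|v_i-v_j|\le VD^{-p-1}\}.$$
Then $j\in I\ne[k]$. List the complement of $I$ as $i_1,\dots,i_m$.

Now translate $(u,\sigma)$ by
$$\sum_{l=1}^m h_l\,\frac{(-v_{i_l},\,1)}{v_j-v_{i_l}} .$$
This moves $u$ by at most $2D^kQ^2=2L/Q$, and $\sigma$ by at most $2D^kQ^2/K\le2/Q$. Given $(z,v,h)$, the pair $(u,\sigma)$ is uniform, so the expectation changes by $O(1/Q)$. The $i$-th factor becomes $\phi_i(f_{w_i}y_i)$, where
$$w_i=\sum_{l=1}^mh_l\,\frac{v_i-v_{i_l}}{v_j-v_{i_l}} .$$

The number $w_{i_l}$ does not depend on $h_l$. For $i\in I$ we have $|w_i-(h_1+\dots+h_m)|\le Q^2/D$. The point $x_i$ has law $\mu$ and is independent of $h$. Apply (T) at $x_i$ with $R=Q^2$, for each possible value of $m$. This lets us replace the product over $i\in I$ by $\Psi_I(f_{u+h_1+\dots+h_m}x)$, at a cost $O_k(1/Q)$.

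Condition on everything except $h$ and apply the second inequality in (2.1). Bound the resulting box norm by the sum over all possible $I$. Jensen's inequality then gives (2.2).

We finish by induction on $k$. Raise (2.2) to the power $2^{k-1}$. With $n=|I|$, we must bound $[\Psi_I]_{H_1,\dots,H_m}^{2^{n-1}}$. For $n=1$ this equals $[\phi_j]_{H_1,\dots,H_{k-1}}$, which also settles $k=2$. For $n\ge2$ it is at most
$$\mathbb E_h\Big|\int\prod_{i\in I}(\partial_h\phi_i)\circ f_{t_i}\,d\mu\Big|^{2^{n-1}}\le C_k\Big(\mathbb E_h[\partial_h\phi_j]_{H_{m+1},\dots,H_{k-1}}+Q^{-1}\Big).$$
Here we used Lemma 2.1 and the inductive hypothesis with $Q^{2A+2}\le Q^B$ in place of $Q$. The last expectation is $[\phi_j]_{H_1,\dots,H_{k-1}}$. ∎

Let $\mathsf A_H\phi=\frac1H\int_0^H\phi\circ f_u\,du$. Consider two further hypotheses, in which we may assume $E(R)\ge R$ and $\Sigma(K)\ge K$.

**(E)** For each $R\ge2$ there is $E(R)$ such that $\|\mathsf A_H\phi-\int\phi\|_1\le1/R$ for all $\phi\in\mathcal L(R)$ and $H\ge E(R)$.

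**(S)** For each $K\ge2$ there is $\Sigma(K)$ such that any $k$ times with $2\le k\le K$ and gaps at least $\Sigma(K)$ are $K$-sheared.

**Corollary 2.3.** Under (T), (E) and (S), $\mathcal E_k(\Delta)\to0$ for every $k$. If $E$ and $\Sigma$ grow polynomially, then $\mathcal E_k(\Delta)\le C_k\Delta^{-c^k}$.

*Proof.* By telescoping, it suffices to bound correlations of order at most $k$ in which one function $\phi$ has mean zero.

We have $[\phi]_H=\|\mathsf A_H\phi\|_2^2$. So Theorem 2.2 with $Q=H_1=E(R)$ gives
$$|\operatorname{Cov}(\psi,\psi'\circ f_t)|\le CR^{-1/2}\quad\text{for }\psi,\psi'\in\mathcal L(R),\ |t|\ge M(R):=\Sigma\big(E(R)^{B^2}\big). \tag{2.3}$$

Let $R\ge2^k$, $H_0=R$ and $H_l=R\,M(H_{l-1}^{2A+2})$. Let $\psi_l$ be $\partial_h\phi$ formed with the first $l$ pairs of variables, and let $\psi_0=\phi$. Then $\int\psi_l$ is the autocorrelation of $\psi_{l-1}$ at time $h_l^1-h_l^0$. With probability at least $1-2/R$, this time has modulus at least $H_l/R$. Lemma 2.1 and (2.3) give
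$$\mathbb E\Big|\int\psi_l\Big|\le\mathbb E\Big|\int\psi_{l-1}\Big|+CR^{-1/2}.$$
Thus $[\phi]_{H_1,\dots,H_l}\le ClR^{-1/2}$.

Theorem 2.2 with $Q=H_{k-1}$ now gives $\mathcal E_k(\Delta)\le C_kR^{-1/2^k}$ once $\Delta\ge\Sigma(H_{k-1}^{B^k})$. In the polynomial case this threshold is at most $R^{C^k}$. ∎

## 3. Proof of Theorem C

We have $f_tx=xu_w$, where $\int_0^w\beta(xu_r)\,dr=t$. Right translation by $u_w$ has Lipschitz constant polynomial in $w$, and $\beta$ is Lipschitz and bounded below. Hence (T) holds with no exceptional set.

We use the decay of matrix coefficients [KM, KS]: for smooth $\psi$ of zero vol-mean,
$$|\langle\psi(\cdot\,u_w),\psi\rangle|\le C|w|^{-c}\mathcal S(\psi)^2,$$
where $\mathcal S$ is a fixed $L^2$ Sobolev norm. Smoothing by convolution lets us replace $\mathcal S(\psi)$ by $\|\psi\|$, with a smaller $c$. Cutting $[0,H]$ into blocks of length $\sqrt H$ then gives
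$$\Big\|\sup_{0\le w\le H}\Big|\int_0^w\psi(xu_r)\,dr\Big|\Big\|_{1}\le C\|\psi\|H^{1-c}. \tag{3.1}$$
Taking $\psi=(\phi-\int\phi\,d\mu)\beta$ proves (E) with $E$ polynomial.

For (S), let $0=t_1<\dots<t_k=t$ and $a_s=\exp(sY)$. Take $x_0$ of law $\mu$ and an independent uniform $\sigma$. Put
$$s=\sigma K/t,\qquad x=x_0a_s,\qquad z_i=f_{t_i}x_0=x_0u_{w_i},\qquad v_i=Kt_i/t .$$
The law of $x$ is within $O(K/t)$ of $\mu$ in total variation. It can therefore be made exactly $\mu$ by changing $x$ on an event of that probability.

Since $a_su_w=u_{e^sw}a_s$, we have $z_ia_s=f_{t_i'}x$, where
$$t_i'=e^{-s}\int_0^{w_i}\beta(x_0u_ra_s)\,dr=t_i-v_i\sigma+O\Big(s\Big|\int_0^{w_i}Y\beta(x_0u_r)\,dr\Big|+s^2t\Big).$$
The function $Y\beta$ has zero vol-mean. By (3.1), all these errors are simultaneously $O(K^2t^{-c})$, outside an event of probability $O(t^{-c})$.

Now $f_{t_i}x=f_{t_i-t_i'}(z_ia_s)$, so (T) gives $d(f_{t_i}x,f_{v_i\sigma}z_i)\le CK^{A+2}t^{-c}$. Thus (S) holds with $\Sigma(K)=K^C$, and Corollary 2.3 applies. ∎

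## 4. Special flows

Write $\tau_n=S_n\Phi$, extended to negative $n$ as a cocycle. Put
$$\rho_n(x)=\min_{0\le j<n}\rho(T^jx),\qquad\pi(x,u)=f_u(x,0).$$
Then $\pi(x,u)=\pi(T^nx,u-\tau_n(x))$ for all $n$. For $t\ge0$, define $N=N(x,t)\le Ct$ by $\tau_N(x)\le t<\tau_{N+1}(x)$.

The maps $T^j$, $0\le j\le n$, are translations on the ball $B(x,\rho_n(x))$. In particular $\rho_n$ is $1$-Lipschitz. Also $\lambda\{\rho_n<\eta\}\le Cn\eta$.

By Hölder's inequality, the part of $X$ above a set $F\subset\mathbb T$ has measure at most $C\lambda(F)^c$. Moreover,
$$\mu\{r>D\}\le CD^{-c},\qquad\lambda\{x:t-\tau_{N(x,t)}(x)>D\}\le CD^{-c}. \tag{4.1}$$
The second bound follows from the first by applying $f_{t-\inf\Phi}$ to the strip $\{r<\inf\Phi\}$.

**Lemma 4.1.** There is $A_0$ such that for each $R\ge2$ there is a set $X_R$ of measure at least $1-1/R$ with the following properties. Its $R^{-A_0}$-neighbourhood in $\mathbb T\times\mathbb R$ lies in $X$. If $\pi(y,u)\in X_R$ and $|u|\le R$, then for all $y',u'$,
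$$d(\pi(y,u),\pi(y',u'))\le R^{A_0}(|y-y'|+|u-u'|).$$
Consequently (T) holds.

*Proof.* Let $\eta$ be a large negative power of $R$, and put
$$X_R=\{(x,r):\eta<r<\Phi(x)-\eta,\ \ \rho(T^jx)>\eta\text{ for }|j|\le R/\inf\Phi+2\}.$$
Its complement has measure at most $2\eta+C(R\eta)^c\le1/R$. The first property follows from $|\Phi'|\le C\rho^{-C}$.

Suppose that $\pi(y,u)=(T^ny,u-\tau_n(y))\in X_R$. Then $|n|\le R/\inf\Phi+1$. On $B(y,\eta/2)$ the map $T^n$ is a translation and $|\tau_n'|\le CR\eta^{-C}$.

If $|y-y'|+|u-u'|\le R^{-A_0}$ with $A_0$ large, it follows that $(T^ny',u'-\tau_n(y'))$ lies in $X$. This point is then $\pi(y',u')$, and the estimate follows. Otherwise the estimate is trivial, since $d\le1$.

To get (T), write $f_u(x,r)=\pi(x,r+u)$ and use (4.1), with $R$ replaced by a large power of $R$. ∎

**Lemma 4.2.** We have $\|\tau_n/n-1\|_1\le Ce(n)^c$ and, for $H\ge1$,
$$\Big\|\mathsf A_H\phi-\int\phi\Big\|_1\le C\|\phi\|\big(e(\lfloor H\rfloor)+1/H\big)^c .$$
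Conversely, if $\mathcal E_2$ decays polynomially, then so does $e$.

*Proof.* Let $|\psi|\le2\Phi$, and let $\psi$ have local Lipschitz constant $C\rho^{-C}$. Cutting $\psi$ off near $Z$ at scale $\eta$ changes it by $O(\eta^c)$ in $L^1$, and gives a function of norm $O(\eta^{-C})$. Optimizing $\eta$ yields $\|S_n\psi/n-\int\psi\|_1\le Ce(n)^c$.

Apply this to $\Phi$ and, for $\|\phi\|\le1$, to $\psi(x)=\int_0^{\Phi(x)}(\phi(x,r)-\int\phi)\,dr$. With $n=\lfloor H\rfloor$,
$$\Big|H\Big(\mathsf A_H\phi(x,r)-\int\phi\Big)-S_n\psi(x)\Big|\le4r+2|\tau_n(x)-H| .$$
Since $\mathsf A_H\phi$ is bounded, Markov's inequality and (4.1) give the second estimate.

For the converse, let $\|\psi\|\le1$. Take $\phi(x,r)=\psi(x)\chi(r)$, where $\chi$ is a fixed bump of integral one supported in $(0,\inf\Phi)$. For $r<\inf\Phi$ we have $H\mathsf A_H\phi(x,r)=S_{N(x,H)}\psi(x)+O(1)$. Polynomial mixing therefore gives
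$$\Big\|S_{N(\cdot,H)}\psi-H\int\psi\Big\|_1\le CH^{1-c}.$$
The case $\psi=1$ bounds $\|N(\cdot,H)-H\|_1$, so we may replace $N(\cdot,H)$ by $\lfloor H\rfloor$. ∎

Call $x$ *$W$-stretched at time $t$* if $n=N(x,t)$ and $v=\tau_n'(x)$ satisfy
$$|v|\ge W^2,\qquad|v|\rho_n(x)\ge2W,\qquad|\tau_n''|\le v^2/W^3\ \text{ on }B(x,W/|v|).$$
This is a pointwise form of the uniform stretching condition of [Ko, KR]. It involves only one time.

**Proposition 4.3.** Suppose that for every $W\ge2$ and $t\ge\Theta(W)$, all $x$ outside a set of measure $1/W$ are $W$-stretched at time $t$. Then (S) holds with $\Sigma(K)=\Theta(K^C)$.

*Proof.* Let $D,R,W$ be successively larger fixed powers of $K$. Let $0=t_1<\dots<t_k$ have gaps at least $\Theta(W)$, with $k\le K$.

Call $x$ *good* if, for each $i\ge2$, it is $W$-stretched at time $t_i$ and $t_i-\tau_{N(x,t_i)}(x)\le D$. For good $x$, put $n_i=N(x,t_i)$, $w_i=\tau_{n_i}'(x)$ and $V=\max|w_i|$. In particular $n_1=w_1=0$. Let $P(x)$ be the dyadic interval containing $x$ whose length lies in $[K/V,2K/V)$.

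The maximal intervals among the $P(x)$ are disjoint and cover the good points. For each maximal $P=[y_P,y_P+\ell)$, fix a good $x_P$ with $P=P(x_P)$, and use its data $n_i,w_i$. Then $\ell\le1/W$. On $P$, each $T^{n_i}$ is a translation, and
$$|\tau_{n_i}(y)-\tau_{n_i}(x_P)-w_i(y-x_P)|\le1/W .$$

Let $(y,r)$ have law $\mu$. If $y\in P$ and $P\times\{r\}\subset X$, put
$$\sigma=\frac{y-y_P}{\ell},\qquad v_i=-w_i\ell,\qquad z_i=\pi\big(T^{n_i}x_P,\ t_i+r-\tau_{n_i}(x_P)-w_i(y_P-x_P)\big).$$
Otherwise take a fixed $z$, $v=(0,K,\dots,K)$ and an independent uniform $\sigma$. Given $(P,r)$, the variable $\sigma$ is uniform. Hence it is uniform and independent of $(z,v)$.

Suppose that $y$ is good, $r\le D$, and $f_{t_i}(y,r)\in X_R$ for every $i$. By (4.1), this has probability at least $1-1/K$. Lemma 4.1 gives $P\times\{r\}\subset X$. Moreover,
$$f_{t_i}(y,r)=\pi\big(T^{n_i}y,\ t_i+r-\tau_{n_i}(y)\big),$$
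and the second argument has modulus at most $2D+2K+1\le R$. By Lemma 4.1, this point is within $2R^{A_0}/W\le1/K$ of $f_{v_i\sigma}z_i$. ∎

## 5. Proof of Theorem A

As in [Ko], stretching comes from convexity. A covering argument will deal with the dependence of $N(x,t)$ on $x$, with no arithmetic input.

Let $\Phi$ have finite type. Choose $C_0$ with $\Xi:=\Phi''+C_0\ge1$. Then $\Xi(y)\asymp\Xi(x)$ whenever $|y-x|\le\rho(x)/2$. For fixed $t$, write
$$n=N(x,t),\qquad m=S_n\Xi(x),\qquad\ell=\rho_n(x),\qquad v=\tau_n'(x).$$
Since $n\le Ct$, there is a constant $C_1$ such that
$$m\ge C_1t\quad\Longrightarrow\quad\tau_n''\asymp m\ \text{ on }B(x,\ell/2). \tag{5.1}$$

**Lemma 5.1.** Let $\delta$ be small. Suppose that $m\ge C_1t$ and $m\ell^2\ge1/\delta$ outside a set of measure $\delta$. Then all $x$ outside a set of measure $C\delta^c$ are $\delta^{-1/7}$-stretched at time $t$.

*Proof.* Discard the exceptional set, the points with $\ell<\delta/t$, and the points with $t-\tau_n(x)>\delta^{-1/2}$. Their total measure is at most $C\delta^c$. Put $\varepsilon=\delta^{1/4}$, and call a remaining point *flat* if $|v|\le\varepsilon m\ell$.

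A remaining point that is not flat has $|v|\ell\ge\delta^{-3/4}$ and $m/v^2\le\delta^{1/2}$. By (5.1) it is $\delta^{-1/7}$-stretched. So it suffices to show that the flat points have measure $O(\varepsilon)$.

Let $x$ be flat. Let $y$ satisfy $s:=|y-x|<\ell/2$ and $N(y,t)\ge n$. Then
$$\tau_n(y)\le t\le\tau_n(x)+\varepsilon^2m\ell^2 .$$
Taylor's formula and (5.1) give $cms^2\le\varepsilon m\ell s+\varepsilon^2m\ell^2$. Hence
$$|y-x|\le C\varepsilon\ell. \tag{5.2}$$

Choose flat points $x_1,x_2,\dots$ successively, and write $\ell_i$ for their values of $\ell$. At each step, minimize $N(\cdot,t)$ among the flat points outside the earlier balls $B(x_i,\ell_i/2)$. For $i<j$ and $s=|x_i-x_j|$, we have $\ell_i\le2s$ and
$$\ell_j\le\rho_{N(x_i,t)}(x_j)\le\ell_i+s\le3s .$$
So the balls $B(x_i,\ell_i/6)$ are disjoint. Thus $\sum\ell_i\le3$, and the process stops because $\ell_i\ge\delta/t$.

Every flat $y$ lies in a first ball $B(x_i,\ell_i/2)$, and then $N(y,t)\ge N(x_i,t)$. By (5.2), the flat points have measure at most $C\varepsilon\sum\ell_i=O(\varepsilon)$. ∎

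We now check the hypotheses of the lemma. Put $n_0=\lfloor t/2\rfloor$. By Lemma 4.2, $n\ge n_0$ outside a set of measure $Ce(n_0)^c$. Since $\int\Xi=\infty$, there is a Lipschitz function $0\le\psi\le\Xi$ with $\int\psi>4C_1$. Comparing with $S_{n_0}\psi$ gives $m\ge C_1t$ outside a set of measure $Ce(n_0)^c$.

**Kochergin flows.** Let $\ell_0=\rho_{n_0}(x)$. The $1$-Lipschitz function $(\ell_0/2-\rho)_+$ has integral at least $\ell_0^2/4$. Its Birkhoff sum of length $n_0$ vanishes on $B(x,\ell_0/2)$. Hence $\ell_0^3/4\le e(n_0)$.

Let $\gamma>0$ be the least exponent of a singularity. Then $m\ge c\ell^{-2-\gamma}$. So when $n\ge n_0$,
$$m\ell^2\ge c\ell_0^{-\gamma}\ge c\,e(n_0)^{-\gamma/3}.$$
Lemma 5.1 therefore applies with $\delta=Ce(n_0)^c$.

By Section 4, the flow satisfies (T), (E) and (S). If (1) holds, then $E$ and $\Sigma$ are polynomial. Corollary 2.3 gives mixing of all orders and (1)$\Rightarrow$(3). The implication (3)$\Rightarrow$(2) is trivial, and (2)$\Rightarrow$(1) is part of Lemma 4.2.

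**Rotations.** A non-Liouville irrational rotation has polynomially decaying discrepancy [KN, Chapter 2]. So (1) follows from Koksma's inequality. Conversely, write $\|\cdot\|_{\mathbb T}$ for the distance to $\mathbb Z$. When $\|q\alpha\|_{\mathbb T}$ is small, testing with $\cos2\pi qx$ gives $e(n)\ge c/q$ for $n=\lfloor1/(100\|q\alpha\|_{\mathbb T})\rfloor$. Thus (1) forces $\|q\alpha\|_{\mathbb T}\ge cq^{-C}$.

**Mixed singularities.** We use two known facts about almost every irreducible IET [Z; MMY, §§1–2].

* Birkhoff sums of mean-zero functions $\psi$ of bounded variation are $O(\|\psi\|_{BV}\,n^{1-c})$. In particular (1) holds.
* Accelerated Rauzy–Veech induction gives partitions into Rokhlin towers such that every tower of stage $l+1$ passes through all towers of stage $l$. If $h_l$ is the largest height at stage $l$, then $h_{l+1}=h_l^{1+o(1)}$, and all floors have length $h_l^{-1+o(1)}$.

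An orbit segment of length $2h_{l+1}$ meets every floor of stage $l$. So every orbit segment of length $n_0$ is $n_0^{-1+o(1)}$-dense.

Let $\gamma>0$ be the exponent of one power singularity. Then $m\ge t^{2+\gamma-o(1)}$ whenever $n\ge n_0$. Also $\ell\ge t^{-1-\gamma/10}$ outside a set of measure $Ct^{-\gamma/10}$. Hence Lemma 5.1 applies with $\delta=Ct^{-c}$, and (3) follows as before. ∎

## 6. Proof of Theorem B

Let $q_m$ be the denominators of $\alpha$. Almost every $\alpha$ has the following two classical properties. The first follows from Koksma's inequality and the metric bound on discrepancy [KN]. The second follows from Lévy's theorem and the ergodicity of the Gauss map.

**(A1)** $|S_n\psi-n\int\psi|\le C\operatorname{Var}(\psi)\log^3n$ for $n\ge2$.

**(A2)** $(\log q_m)/m$ has a positive finite limit, and every finite block of partial quotients occurs with positive frequency.

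We record three estimates. Direct integration gives, for small $\theta$,
$$\|\Phi(\cdot+\theta)-\Phi\|_1\le C|\theta|\log(1/|\theta|). \tag{6.1}$$
Applying (A1) to $\Phi\mathbf 1_{\rho>H^{-2}}$ shows that, outside a set of measure $C/H$,
$$|\tau_j-j|\le C\log^4H\qquad\text{for all }|j|\le H. \tag{6.2}$$
Finally, for large $t$ put $\eta_t=t^{-1}\log^4t$ and $J_t=\int_{\rho>\eta_t}\Phi'$. Then $J_t\sim(b-a)\log t$. By (A1),
$$S_j(\Phi'\mathbf 1_{\rho>\eta_t})=jJ_t+O(t)\qquad\text{for }0\le j=O(t). \tag{6.3}$$

### 6.1. Stretching and order two

Let $\delta=(\log t)^{-1/3}$ and $n=N(x,t)$. Outside a set of measure $C\delta$ we have $t/2\le n\le Ct$ and $\rho_n(x)\ge\delta/t$. Apply Markov's inequality to sums of length $Ct$, truncated to $\rho\ge\delta/t$. Outside a further set of measure $C\delta$, this gives
$$S_n(|\Phi'|\mathbf 1_{\rho\le\eta_t})(x)\le\delta^{-1}t\log\log t,\qquad S_n(\rho^{-2})(x)\le\delta^{-2}t^2 .$$
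By (6.3), $|\tau_n'(x)|\ge ct\log t$. Also $|\tau_n''|\le C\delta^{-2}t^2$ on $B(x,\rho_n(x)/2)$. So $x$ is $(\log t)^{1/4}$-stretched when $t$ is large.

Proposition 4.3 and Lemma 4.2 now give
$$\Sigma(K)\le\exp(K^C),\qquad E(R)\le R^C. \tag{6.4}$$
By (2.3), $\mathcal E_2(\Delta)\le C(\log\Delta)^{-c}$.

### 6.2. The lower bound

Adding constant functions shows that $\mathcal E_k\ge\mathcal E_3$. So let $k=3$ and $\Delta\to\infty$. We find three times at which the shears are almost in arithmetic progression.

For a denominator $q$, let $\theta$ be $q\alpha$ minus the nearest integer. By (A2), we can choose $q\in[2\Delta,\Delta^2]$ so that $q|\theta|\to0$. Put
$$L=\log\log q,\qquad\kappa=\theta qJ_q,\qquad s(x)=q-\tau_q(x),\qquad F(x)=\tau_q(x+\theta)-\tau_q(x)-\kappa .$$
The times $0,q,2q+\kappa$ have gaps at least $\Delta$, and
$$f_q(x,r)=\pi(x+q\alpha,\ r+s(x)),\qquad f_{2q+\kappa}(x,r)=\pi(x+2q\alpha,\ r+2s(x)-F(x)).$$

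The set $\{\rho_q>2|\theta|\}$ has measure $1-o(1)$. On it, $F(x)=\int_0^\theta(\tau_q'(x+y)-qJ_q)\,dy$. By (6.3),
$$\int_{\rho_q>2|\theta|}|F|\le Cq|\theta|\Big(1+\int_{|\theta|<\rho\le\eta_q}|\Phi'|\Big)\le CL .$$
Hence, with $\mu$-probability $1-o(1)$, we have $|F(x)|\le L^2$, $r\le L$ and $|s(x)|\le C\log^4q$.

Apply (6.2) with $H=\log^5q$ at the points $x+q\alpha$ and $x+2q\alpha$. With probability $1-o(1)$, the base coordinates of our three points are
$$x_1=x,\qquad x_2=x+(q+N_2)\alpha,\qquad x_3=x+(2q+N_3)\alpha,$$
where $N_2=s(x)+O(L^4)$ and $N_3=2s(x)+O(L^4)$ are integers. Thus $x_1-2x_2+x_3=j\alpha$ for an integer $j=O(L^4)$.

By Dirichlet's theorem, choose $1\le p\le L^5$ with $\|p\alpha\|_{\mathbb T}\le L^{-5}$. For $\chi(x,r)=e^{2\pi ipx}$ we obtain
$$\int\chi\cdot(\chi^{-2}\circ f_q)\cdot(\chi\circ f_{2q+\kappa})\,d\mu\longrightarrow1 .$$
Since $p\to\infty$, the Riemann–Lebesgue lemma gives $\int\chi\,d\mu\to0$. The three functions have norm $O(L^5)$. Taking real and imaginary parts gives $\mathcal E_3(\Delta)\ge cL^{-15}$, as required.

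The conclusion persists if the three functions are multiplied by a fixed smooth cutoff with values in $[0,1]$ and integral close to one. So it also holds for smooth observables supported away from the singularity.

### 6.3. The upper bound

**Proposition 6.1.** For every $n$ and all $R\ge R_n$, there is $H\in[R,\exp(R^C)]$ such that every mean-zero $\phi\in\mathcal L(1)$ satisfies
$$[\phi]_{H,\dots,H}\le C_n/R\qquad(n\text{ entries}).$$
The constant $C$ does not depend on $n$.

Given this, apply Theorem 2.2 with $Q=\exp(R^C)$, together with telescoping and (6.4). We get $\mathcal E_k(\Delta)\le C_kR^{-1/2^{k-1}}$ once $\log\log\Delta\ge C_kR^C$. This completes the proof of Theorem B.

To prove the proposition, we use many almost independent scales to produce a random time shift at a single vertex of the cube. The argument is in the spirit of the Gowers uniformity of digital sequences [Kon].

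*Proof.* Implied constants may depend on $n$. Put
$$M=\lceil(RE(R))^2\rceil,\qquad\varepsilon=(MR^{A+1})^{-2},\qquad N=\lceil MR^2/\varepsilon\rceil,\qquad H=\exp(2N^2).$$
Let $L$ be a large fixed power of $N$, and let $Q$ be a large fixed power of $L$. All exponents are independent of $n$.

Call a denominator $p$ *regular* if the next $2n$ partial quotients equal $1$. Then
$$\|j\alpha\|_{\mathbb T}\ge2^{-2n-1}/p\qquad\text{for }0<j\le np. \tag{6.5}$$
By (A2), there are regular denominators $p_1,\dots,p_N$ with $p_i\ge Qp_{i-1}$, where $p_0=1$, and with $\log p_N=O(N\log Q)$. For large $R$ this gives $\log p_N\le N^2$.

**Step 1: changing the distribution of the steps.** For $l\le n$ and $\nu\in\{0,1\}$, let
$$h_l^\nu=u_l^\nu+\sum_{i=1}^N\xi_{i,l}^\nu\,p_i .$$
Here the $u_l^\nu$ are uniform in $[0,L]$, the $\xi_{i,l}^\nu$ are uniform in $\{0,1\}$, and all are independent.

We have $h_l^\nu\le H/R$. So adding $h$ to the uniform variables defining $[\phi]_{H,\dots,H}$ costs $O(1/R)$. Apply the first inequality in (2.1) to the average over $h$, then use Hölder's inequality and the invariance of $\mu$. This gives
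$$[\phi]_{H,\dots,H}\le\mathbb E\int\partial_h\phi\,d\mu+O(1/R).$$
Write $h^\omega=u^\omega+\sum_ij_i^\omega p_i$, where $0\le j_i^\omega\le n$.

**Step 2: decoupling the scales.** Put $Y_i(j,x)=jp_i-\tau_{jp_i}(x)$, and let $Y_i(x)$ be the vector of these numbers for $0\le j\le n$. We claim that
$$\mathbb E\int\partial_h\phi\,d\mu=\mathbb E\int\prod_\omega\phi\circ f_{t_\omega}\,d\mu+O(1/R),\qquad t_\omega=u^\omega+\sum_iY_i(j_i^\omega,x_i), \tag{6.6}$$
where $x_1,\dots,x_N$ are new independent uniform points of $\mathbb T$.

The cocycle identity gives $\tau_{jp}(x+s\alpha)-\tau_{jp}(x)=\tau_s(x+jp\alpha)-\tau_s(x)$. So by (6.1), for integers $s\ge0$ and small $\theta$,
$$\|Y_i(\cdot+s\alpha)-Y_i\|_1=O(sN^2/p_i),\qquad\|Y_i(\cdot+\theta)-Y_i\|_1=O\big(p_i|\theta|\log(1/|\theta|)\big). \tag{6.7}$$

Let $s=\sum_ij_ip_i$ with $0\le j_i\le n$. Split $\tau_s$ into blocks of lengths $j_1p_1,j_2p_2,\dots$. The $i$-th block starts at time $O(p_i/Q)$, so (6.7) applies. We obtain
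$$\|s\alpha\|_{\mathbb T}=O(1/Q),\qquad\Big\|s-\tau_s-\sum_iY_i(j_i,\cdot)\Big\|_1=O(N^3/Q). \tag{6.8}$$

Next fix $i$, and let $s$ be uniform in $\{0,\dots,S-1\}$, where $S=\lceil p_{i-1}\sqrt Q\rceil$. By (A1) and monotone rearrangement, $s$ can be coupled with a uniform $y\in\mathbb T$ so that $\|s\alpha-y\|_{\mathbb T}\le CS^{-1}\log^3S$. Let $x$ be uniform and independent of $(s,y)$.

Evaluate $(\mathrm{id},Y_1,\dots,Y_i)$ at the uniform point $x+s\alpha$. By (6.7), the result is within $O(N^8Q^{-1/2})$ in $L^1$ of
$$\big(x+y,\ Y_1(x+y),\dots,Y_{i-1}(x+y),\ Y_i(x)\big).$$
The points $x+y$ and $x$ are independent. Repeat this for $i=N,\dots,1$. We obtain a coupling of a uniform $x$ with independent uniform points $x_0,\dots,x_N$ such that
$$\mathbb E\Big(|x-x_0|+\sum_i|Y_i(x)-Y_i(x_i)|\Big)=O(N^9Q^{-1/2}). \tag{6.9}$$

Now fix the variables $u,\xi$, and put $s^\omega=\sum_ij_i^\omega p_i$. Compare the points
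$$f_{h^\omega}(x,r)=\pi\big(x+s^\omega\alpha,\ r+u^\omega+s^\omega-\tau_{s^\omega}(x)\big)\quad\text{and}\quad f_{t_\omega}(x_0,r)=\pi(x_0,r+t_\omega).$$
By (6.8) and (6.9), their arguments differ by at most $Q^{-1/4}$ outside an event of probability $O(N^9Q^{-1/4})$. By (6.2), $|t_\omega|=O(L)$ outside an event of probability $O(N/H)$.

Integrate over $0\le r<\Phi(x_0)$. Then $(x_0,r)$ has law $\mu$ and is independent of the $t_\omega$. By Hölder's inequality, the two exceptional events above have measure $O(1/R)$. Outside a further set of measure $O(1/R)$, we have $r\le L$, and $(x_0,r)$ and all the $f_{t_\omega}(x_0,r)$ lie in $X_{L^2}$.

On the remaining set, Lemma 4.1 shows that $r<\Phi(x)$ and that the compared points are within $1/R$. The regions $0\le r<\Phi(x)$ and $0\le r<\Phi(x_0)$ both have total measure one. This proves (6.6).

**Step 3: a random shift at one vertex.** Call $i$ *active* if both of the following hold:

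* $\xi_{i,l}^0=0$ and $\xi_{i,l}^1=1$ for all $l$, so that $j_i^\omega=|\omega|:=\sum_l\omega_l$;
* $x_i\in(\beta_i,\beta_i+\varepsilon/p_i)$, where $\beta_i=-s_i\alpha$ for some integer $s_i\in[(n-1)p_i,np_i)$.

By (6.5), these $p_i$ intervals are disjoint. So the indices are active independently, each with probability $4^{-n}\varepsilon$. By Chebyshev's inequality, at least $M$ indices are active with probability $1-O(1/R)$.

For active $i$, write $p=p_i$ and $x_i=\beta_i+(\varepsilon/p)e^{-\zeta_i}$. Given $\beta_i$, the variable $\zeta_i$ is a standard exponential.

Let $y\in(\beta_i,\beta_i+\varepsilon/p)$ and $j\le n$. By (6.5), the points $y+s\alpha$ with $0\le s<jp$ and $s\ne s_i$ are at distance at least $c_n/p$ from each other and from $0$. Those with $\rho\le\eta_p$ therefore contribute $O(p\log\log p)$ to the sum of $\Phi'$. With (6.3), this gives
$$\sum_{0\le s<jp,\ s\ne s_i}\Phi'(y+s\alpha)=jpJ_p+O(p\log N).$$

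The omitted index $s_i$ occurs in $\tau_{jp}$ only when $j=n$. Its contribution to $\tau_{np}(x_i)$ is
$$\Phi(x_i-\beta_i)=a\zeta_i+\text{const}+O(\sqrt\varepsilon).$$
Integrating the preceding sum from $\beta_i$ to $x_i$, we obtain
$$Y_i(j,x_i)=c_{i,j}-jw_i-a\zeta_i\mathbf 1_{j=n}+O(\sqrt\varepsilon).$$
Here $c_{i,j}$ depends on $x_i$ only through $\beta_i$, and $w_i=(x_i-\beta_i)pJ_p=O(N^2)$.

Condition on the $\xi$'s, on the active set, on the $\beta_i$, and on all $x_i$ except those of the first $M$ active indices. Then
$$t_\omega=u^\omega+c_\omega-|\omega|w-a\zeta\,\mathbf 1_{|\omega|=n}+O(M\sqrt\varepsilon).$$
Here the $c_\omega$ are constants, $w=O(MN^2)$, and $\zeta$ is a sum of $M$ independent standard exponentials. The variables $u$ are independent of $(w,\zeta)$.

By (T) at time zero, dropping the error term costs $O(1/R+R^AM\sqrt\varepsilon)=O(1/R)$. Translating every $u_l^1$ by $w$ removes the term $|\omega|w$, at a cost $O(MN^2/L)=O(1/R)$.

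Now $\zeta$ occurs in only one factor of (6.6). So the right side of (6.6) is at most
$$\|\mathbb E_\zeta\,\phi\circ f_{-a\zeta}\|_1+O(1/R).$$
The density of $\zeta$ is unimodal, with maximum $O(M^{-1/2})$. Translating $a\zeta$ by at most $E(R)$ therefore changes its law by $O(E(R)M^{-1/2})=O(1/R)$ in total variation. Hence the last norm is at most
$$\|\mathsf A_{E(R)}\phi\|_1+O(1/R)=O(1/R).$$
This proves the proposition. ∎
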